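\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{A Junta Theorem with the Optimal Exponent\\ for Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathrm{Pr}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\as}{\mathbb{AS}}
\newcommand{\ns}{\mathbb{NS}}
\newcommand{\cube}{\{-1,1\}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{defn}{Definition}

\begin{document}
\maketitle

\section{Introduction}

A function $f:\cube^n\rightarrow\cube$ is a degree-$d$ \emph{polynomial threshold function} (PTF) if it is the sign of a real polynomial of degree at most $d$. It is an \emph{$N$-junta} if it depends on at most $N$ variables. Friedgut's theorem \cite{Friedgut} says that any Boolean function is $\epsilon$-close to a $2^{O(\as(f)/\epsilon)}$-junta, where $\as(f)$ is its average sensitivity, or total influence (see Section \ref{sensSec}). The exponential is necessary in general. In 2009, Diakonikolas and Servedio showed that it can be replaced by a polynomial for halfspaces, and they proposed that the same is true in every degree \cite[Conjecture 1]{DS}:

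\begin{conj}[Diakonikolas--Servedio]\label{DSConj}
Every degree-$d$ PTF $f$ is $\epsilon$-close to an $(\as(f)/\epsilon)^{O(d)}$-junta.
\end{conj}

The majority function has average sensitivity $\Theta(\sqrt n)$, and any good approximation to it uses $\Omega(n)$ variables. The exponent of $\as(f)$ must therefore be at least $2$. We prove the conjecture, and we show that up to logarithmic factors the exponent is $2$ in every fixed degree.

\begin{thm}\label{mainThm}
Let $f$ be a degree-$d$ PTF and let $0<\epsilon<1/2$. Then $f$ is $\epsilon$-close to a degree-$d$ PTF that depends on at most
$$
(2d)^{O(d)}\left(\frac{\as(f)}{\epsilon}\right)^2\left(\log\frac{1+\as(f)}{\epsilon}\right)^{2d-2}
$$
variables.
\end{thm}

\begin{cor}\label{DSCor}
Conjecture \ref{DSConj} holds, with an absolute constant in the exponent $O(d)$.
\end{cor}

For halfspaces the bound is $O(\as(f)^2/\epsilon^2)$, which is optimal. In higher degree some power of the logarithm is necessary: Section \ref{lowerSec} shows that $2d-2$ cannot be replaced by anything smaller than $d-1$.

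Theorem \ref{mainThm} comes from a statement about noise sensitivity. For PTFs, it replaces the exponential junta size in Bourgain's theorem \cite{Bourgain} by a nearly linear one.

\begin{thm}\label{noiseThm}
Let $f$ be a degree-$d$ PTF and let $0<\delta,\eta\leq 1/2$. Then $f$ is $(32\delta^{-1/2}\ns_\delta(f)+\eta)$-close to a degree-$d$ PTF that depends on at most
$$
(2d)^{O(d)}\,\delta^{-1}\left(\log\frac{1}{\delta\eta}\right)^{2d-2}
$$
variables.
\end{thm}

The same tools bound the spectral entropy $\Ent(f)=\sum_S\hat f(S)^2\log(1/\hat f(S)^2)$. The Fourier Entropy--Influence Conjecture of Friedgut and Kalai \cite{FK} asserts that $\Ent(f)=O(\as(f))$ for all Boolean $f$.

\begin{thm}\label{entThm}
If $f$ is a degree-$d$ PTF, then
$$
\Ent(f)=O\left(d\log(2d)\,\as(f)+(d-1)\sum_{i:\,\Inf_i(f)>0}\Inf_i(f)\log\log\frac{e}{\Inf_i(f)}\right).
$$
In particular, the Fourier Entropy--Influence Conjecture holds for all halfspaces.
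\end{thm}

By concavity, the last sum is at most $\as(f)\log\log(en/\as(f))$. For fixed $d\geq2$ we thus obtain the conjectured inequality only up to this doubly logarithmic factor.

\subsection{Previous Work}

For $d=1$, the junta constructed in \cite{DS} has size $\as(f)^2\mathrm{poly}(1/\epsilon)$, with a large power of $1/\epsilon$. Diakonikolas, Jaiswal, Servedio, Tan and Wan \cite{DJSTW} later proved a version of Bourgain's theorem for halfspaces with a junta of polynomial size. For $d\geq 2$, we know of no earlier bound that is subexponential in $\as(f)$. The regularity lemmas of \cite{DSTW,Kane} decompose a PTF by a decision tree of small depth, but the number of different variables in the tree may be exponential in that depth.

Work on the sensitivity of PTFs has mostly concerned upper bounds. After the first nontrivial estimates \cite{DHK}, Kane \cite{Kane} proved that $\as(f)\leq\sqrt n(\log n)^{O_d(1)}$, and a recent preprint \cite{OpenAI} gives $\as(f)\leq 8d\sqrt n$. Theorem \ref{mainThm} is a converse. For fixed $d$ and $\epsilon$, a PTF that is $\epsilon$-far from every $N$-junta has average sensitivity $\Omega_{d,\epsilon}(\sqrt N/(\log N)^{d-1})$.

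The spectral entropy of a halfspace was shown to be $O(\sqrt n)$ in \cite{CKLS}, and the Entropy--Influence Conjecture was proved for random halfspaces in \cite{CKKLS}. We are not aware of an earlier proof for all halfspaces. For general Boolean functions, see \cite{KKLMS} and the bound $O(\sum_i\Inf_i(f)\log(e/\Inf_i(f)))$ of Han \cite{Han}.

\subsection{Overview of our Technique}

Our starting point is the main idea of \cite{Kane}. Kane compares the derivative of a polynomial $p$ with the value of $p$ at the same point, rather than with a norm of $p$. He truncates this ratio and sums it over blocks of coordinates. The sum is then controlled by strong anticoncentration, which is carried to the hypercube by invariance and regularity.

We use this comparison to identify \emph{which} coordinates are sensitive. Call a coordinate prominent at $x$ if its entry of $\nabla p(x)$ stands out from the others, as measured by a sum of truncated ratios. Kane's method shows that after noise of rate $\delta$ is applied to any point, the sensitive coordinates are likely to be among roughly $1/\delta$ prominent ones. The prominent coordinates vary from point to point, and the main new step is to show that they almost always lie in one fixed set that is larger only by a polylogarithmic factor. An $L^1$ Poincar\'e inequality then shows that $f$ is close to a function of this set.

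Section \ref{backgroundSec} collects the background that we need. Section \ref{overviewSec} sketches the case of halfspaces and defines prominence. Section \ref{mainSec} proves Theorems \ref{mainThm} and \ref{noiseThm} and Corollary \ref{DSCor}, and gives the lower bound. Theorem \ref{entThm} is proved in Section \ref{entSec}.

\section{Background and Notation}\label{backgroundSec}

\subsection{Notation}

The letters $A$ and $B$ denote independent uniform points of the hypercube. Polynomials are multilinear, ``degree-$d$'' means of degree at most $d$, and $d\geq1$. We set $\sgn(0)=1$. Logarithms are natural unless a base is shown, and implied constants are absolute unless they carry a subscript. Boolean functions $f$ and $g$ are $\epsilon$-close if $\pr(f(A)\neq g(A))\leq\epsilon$.

We identify $g:\cube^n\rightarrow\R$ with its Fourier expansion $\sum_S\hat g(S)\prod_{i\in S}x_i$, and we write $\partial_ig$ for its partial derivatives and $\nabla g$ for its gradient. If $x^i$ is $x$ with coordinate $i$ negated, then $|\partial_ig(x)|=|g(x)-g(x^i)|/2$. The Euclidean norm of a vector $v$ is $|v|$, and $\|g\|_t=\E[|g(A)|^t]^{1/t}$.

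\subsection{Polynomials with Random Inputs}

We use hypercontractivity in two standard forms, both found in \cite[Chapter 9]{OD}.

\begin{lem}\label{hypLem}
If $p$ has degree $d$, then $\|p\|_4\leq 3^{d/2}\|p\|_2$. Consequently, by the triangle inequality in $L^2$, a sum $Z$ of squares of degree-$d$ polynomials satisfies $\E[Z(A)^2]\leq 9^d\,\E[Z(A)]^2$.
\end{lem}

Two uniform points $x,y$ are \emph{$\theta$-correlated} if the pairs $(x_i,y_i)$ are independent and $\E[x_iy_i]=\theta$ for all $i$.

\begin{lem}[Small-Set Expansion]\label{SSELem}
If $E\subseteq\cube^n$ has measure $\mu$ and $x,y$ are $\theta$-correlated, then
$$
\pr(x\in E\textrm{ and }y\in E)\leq\mu^{2/(1+|\theta|)}\leq\mu^{2-2|\theta|}.
$$
\end{lem}

This is usually stated for $\theta\geq0$. The general case follows because the probability equals $\sum_S\theta^{|S|}\widehat{1_E}(S)^2$.

\subsection{Sensitivity and Influence}\label{sensSec}

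\begin{defn}
The influence of coordinate $i$ on $g$ is $\Inf_i(g)=\|\partial_ig\|_2^2=\sum_{S\ni i}\hat g(S)^2$. For Boolean $f$, coordinate $i$ is \emph{pivotal} at $x$ if $f(x)\neq f(x^i)$, and $\as(f)=\sum_i\Inf_i(f)$.
\end{defn}

A degree-$d$ polynomial satisfies $\sum_i\Inf_i(p)\leq d\,\var(p(A))$. If a Boolean function takes its less likely value with probability $\mu$, the edge isoperimetric inequality \cite[Chapter 2]{OD} gives
\begin{equation}\label{isoEqn}
\as(f)\geq2\mu\log_2(1/\mu).
\end{equation}

\begin{defn}
For $0<\delta\leq1/2$, write $y\sim N_\delta(x)$ if $y$ is obtained by negating each coordinate of $x$ independently with probability $\delta$. Let $T_\delta g(x)=\E_{y\sim N_\delta(x)}[g(y)]$. For Boolean $f$, let $\ns_\delta(f)=\pr(f(A)\neq f(y))$, where $y\sim N_\delta(A)$.
\end{defn}

The operator $T_\delta$ multiplies $\hat g(S)$ by $(1-2\delta)^{|S|}$. It follows that $\partial_iT_\delta g=(1-2\delta)T_\delta\partial_ig$ and that $\ns_\delta(f)\leq\delta\,\as(f)$. The next two lemmas are known (for the second see \cite{BL}), and we include their short proofs.

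\begin{lem}\label{gradLem}
If $|h|\leq1$, then for every $x$,
$$
\sum_i(T_\delta\partial_ih(x))^2\leq\frac1{4\delta(1-\delta)}\qquad\textrm{and}\qquad|\nabla T_\delta h(x)|\leq\frac1{2\sqrt\delta}.
$$
\end{lem}
\begin{proof}
Let $y\sim N_\delta(x)$ and $\sigma^2=4\delta(1-\delta)$. The variables $\xi_i=(y_i-\E[y_i])/\sigma$ are orthonormal, and $\E[h(y)\xi_i]=\sigma T_\delta\partial_ih(x)$. Bessel's inequality gives the first bound. The second follows since $(1-2\delta)^2\leq1-\delta$.
\end{proof}

\begin{lem}[$L^1$ Poincar\'e Inequality]\label{poincareLem}
Every $g:\cube^n\rightarrow\R$ satisfies $\|g-\E[g]\|_1\leq\frac\pi2\E[|\nabla g(A)|]$.
\end{lem}
\begin{proof}
Let $h=\sgn(g-\E[g])$. By Cauchy--Schwarz and Lemma \ref{gradLem},
$$
\|g-\E[g]\|_1=\sum_{S\neq\emptyset}\hat g(S)\hat h(S)=\int_0^1\sum_i\E[\partial_ig\cdot T_{(1-r)/2}\partial_ih]\,dr\leq\E[|\nabla g(A)|]\int_0^1\frac{dr}{\sqrt{1-r^2}}.
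$$
The last integral equals $\pi/2$.
\end{proof}

\subsection{Invariance and Regularity}

A polynomial is \emph{$\tau$-regular} if $\Inf_i(p)\leq\tau\,\var(p(A))$ for all $i$. The following is Kane's Gaussian strong anticoncentration lemma, transferred to the hypercube by his version of the invariance principle of \cite{MOO}. In the arXiv version of \cite{Kane}, these are Lemma 9 and Proposition 13, combined as in the proof of Proposition 19.

\begin{lem}[Kane]\label{kaneLem}
If $p$ is a nonconstant, $\tau$-regular, degree-$d$ polynomial and $0<s\leq1$, then
$$
\pr(|p(A)|\leq s|B\cdot\nabla p(A)|)=O(d^2s+d\tau^{1/(8d)}).
$$
\end{lem}

For any vector $v$, the Paley--Zygmund inequality gives $\pr(|B\cdot v|\geq|v|/2)\geq3/16$. Hence for such $p$ and for $s\leq1/2$,
\begin{equation}\label{kaneEqn}
\pr(|p(A)|\leq s|\nabla p(A)|)=O(d^2s+d\tau^{1/(8d)}).
\end{equation}

We also need a regularity lemma whose conclusion concerns the polynomials at the leaves and not only their signs. The proof follows \cite{DSTW} and \cite[Lemma 16]{Kane}, with cruder parameters.

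\begin{lem}\label{regLem}
Let $p$ have degree $d$ and let $0<\tau,\gamma\leq1/2$. There is a decision tree of depth at most $2^{O(d)}\tau^{-2}\log(1/\gamma)$ such that, with probability at least $1-\gamma$, the point $A$ reaches a leaf $\rho$ whose restricted polynomial satisfies
\begin{equation}\label{leafEqn}
\Inf_i(p_\rho)\leq\tau\|p_\rho\|_2^2\quad\textrm{for all }i.
\end{equation}
\end{lem}
\begin{proof}
The zero polynomial satisfies \eqref{leafEqn}, so assume that $\|p\|_2=1$. Put $\kappa=\tau^2/(32d\cdot81^d)$ and query the coordinates of influence greater than $\kappa$, of which there are at most $d/\kappa$. Let $\rho$ be the resulting random restriction.

The quantity $\|p_\rho\|_2^2$ is a sum of squares of degree-$d$ polynomials in $\rho$, and its mean is $1$. By Lemma \ref{hypLem} and Paley--Zygmund, it is at least $1/2$ with probability at least $9^{-d}/4$. For each unqueried $i$, the quantity $\Inf_i(p_\rho)$ is also such a sum, with mean $\Inf_i(p)\leq\kappa$. Therefore
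$$
\pr\left(\max_i\Inf_i(p_\rho)>\tau/2\right)\leq4\tau^{-2}9^d\sum_{i\textrm{ unqueried}}\Inf_i(p)^2\leq4\tau^{-2}9^d\kappa d=9^{-d}/8.
$$
So \eqref{leafEqn} holds with probability at least $9^{-d}/8$. Repeat the construction at the leaves where it fails, for a total of $\lceil8\cdot9^d\log(1/\gamma)\rceil$ rounds.
\end{proof}

\section{Overview of our Technique}\label{overviewSec}

\subsection{The Case of Halfspaces}

We first sketch Theorem \ref{noiseThm} for $f(x)=\sgn(w\cdot x-t)$. The sketch is not used in the proofs.

The function $g=T_\delta f$ is near $\pm1$ outside a set of measure $O(\ns_\delta(f))$, and its gradient is $O(\delta^{-1/2})$ everywhere. Suppose that no coordinate outside a set $H$ can change $g$ by more than a small constant. Round $g$ to $\pm1$ wherever $|g|\geq1/2$. The derivatives of the rounded function in the directions outside $H$ then vanish except on a set of measure $O(\ns_\delta(f))$. Lemma \ref{poincareLem} shows that $f$ is $O(\delta^{-1/2}\ns_\delta(f))$-close to a function of the coordinates in $H$.

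For a halfspace, take $H$ to be the $C/\delta$ coordinates of largest weight, where $C$ is a large constant. A coordinate $i\notin H$ is pivotal at $y$ only if $|w\cdot y-t|\leq2|w_i|$. The noise typically resamples $\Omega(C)$ coordinates of weight at least $|w_i|$, so by the Littlewood--Offord theorem this event has probability $O(C^{-1/2})$. Thus $|\partial_ig|$ is small everywhere, as required.

In higher degree the role of $w$ is played by $\nabla p(x)$, which depends on $x$. The sizes $\|\partial_ip\|_2$ are not a good substitute. The points that matter form a set of small measure, and the largest terms of $p$ may vanish on that set. We therefore work with pointwise ratios.

\subsection{The Function $\Phi$ and Prominent Coordinates}

Kane's recursion is driven by the quantity $\alpha(p)=\E[\min(1,|B\cdot\nabla p(A)|^2/p(A)^2)]$, summed over restrictions of $p$ to blocks. We use the corresponding pointwise sum for blocks of size one.

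\begin{defn}
With the conventions $0/0=0$ and $a/0=\infty$ for $a>0$, let
$$
\Phi_p(x)=\sum_j\min\left(1,\frac{\partial_jp(x)^2}{p(x)^2}\right).
$$
\end{defn}

\begin{defn}
Let $q\geq1$. Coordinate $i$ is \emph{$q$-prominent} in a vector $v\in\R^n$ if $v_i\neq0$ and
$$
\sum_j\min\left(1,\frac{v_j^2}{v_i^2}\right)\leq q.
$$
Given $p$, we say that $i$ is $q$-prominent at $x$ if it is $q$-prominent in $\nabla p(x)$. We let $\mu_i(q)$ be the probability that $i$ is $q$-prominent at $A$.
\end{defn}

All of our upper bounds rest on two propositions. The first says that pivotal coordinates are usually prominent.

\begin{prop}\label{pivotProp}
There is an absolute constant $C_0$ with the following property. Let $f=\sgn(p)$ with $p$ of degree $d$, let $0<\delta,\gamma\leq1/2$, and let $q\geq\delta^{-1}(d/\gamma)^{C_0d}$. Then for every $x$, with probability at least $1-\gamma$ over $y\sim N_\delta(x)$, every coordinate that is pivotal at $y$ is $q$-prominent at $y$.
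\end{prop}

The second says that few coordinates have even a very small chance of being prominent.

\begin{prop}\label{countProp}
Let $p$ have degree $d$, let $q\geq1$, and let $k$ be a positive integer. Then
$$
\#\{i:\mu_i(q)\geq e^{-k}\}\leq500\,q\,k^{2d-2}.
$$
\end{prop}

\section{Proof of the Main Theorem}\label{mainSec}

Sections \ref{pivotSec} and \ref{countSec} prove the two propositions. Section \ref{togetherSec} deduces the junta theorems, and Section \ref{lowerSec} shows that they are nearly tight.

\subsection{Pivotal Coordinates are Prominent}\label{pivotSec}

Because its terms are truncated, $\Phi_p$ satisfies a form of strong anticoncentration with no regularity assumption.

\begin{lem}\label{phiLem}
There is an absolute constant $C\geq1$ such that for every degree-$d$ polynomial $p$ and every $0<\gamma\leq1/2$,
$$
\pr\left(\Phi_p(A)>(d/\gamma)^{Cd}\right)\leq\gamma.
$$
\end{lem}
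\begin{proof}
Let $c>0$ be a small absolute constant, and put $s=c\gamma/d^2$ and $\tau=(c\gamma/d)^{16d}$. Take the tree of Lemma \ref{regLem} with failure probability $\gamma/2$. Its depth $D$ is at most $(d/\gamma)^{O(d)}$. Each queried coordinate contributes at most $1$ to $\Phi_p$, so $\Phi_p\leq D+\Phi_{p_\rho}$ on the leaf $\rho$. It is therefore enough to show that $\pr(\Phi_{p_\rho}(A)>s^{-2})\leq\gamma/2$ at each leaf satisfying \eqref{leafEqn}.

If $p_\rho=0$, then $\Phi_{p_\rho}=0$. Otherwise normalize so that $\|p_\rho\|_2=1$. We can have $\Phi_{p_\rho}(A)>s^{-2}$ only if
\begin{equation}\label{badEqn}
|p_\rho(A)|\leq s|\nabla p_\rho(A)|.
\end{equation}
If $\var(p_\rho(A))\geq\sqrt\tau$, then $p_\rho$ is $\sqrt\tau$-regular. By \eqref{kaneEqn}, the probability of \eqref{badEqn} is then $O(d^2s+d\tau^{1/(16d)})=O(c\gamma)$.

If $\var(p_\rho(A))<\sqrt\tau$, then $|\E[p_\rho]|\geq3/4$. The inequalities of Chebyshev and Markov give
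$$
\pr(|p_\rho(A)|\leq1/2)\leq16\sqrt\tau,\qquad\pr(|\nabla p_\rho(A)|\geq1)\leq d\sqrt\tau.
$$
So \eqref{badEqn} again has probability $O(c\gamma)$. Taking $c$ small enough finishes the proof.
\end{proof}

We now apply Lemma \ref{phiLem} to the restriction of $p$ to a random block.

\begin{proof}[Proof of Proposition \ref{pivotProp}]
Let $L=(2d/\gamma)^{Cd}\geq4$, and choose $C_0$ so that the hypothesis implies $q\geq8L/\delta$.

If $i$ is pivotal at $y$, then $\partial_ip(y)\neq0$ and $|p(y)|\leq2|\partial_ip(y)|$. Hence
$$
\sum_j\min\left(1,\frac{\partial_jp(y)^2}{\partial_ip(y)^2}\right)\leq4\Phi_p(y).
$$
It thus suffices to prove that $\pr(\Phi_p(y)>2L/\delta)\leq\gamma$.

Generate $y$ by placing each coordinate in a set $R$ independently with probability $2\delta$, and then resampling the coordinates of $x$ in $R$ uniformly. Let
$$
W=\sum_{j\in R}\min\left(1,\frac{\partial_jp(y)^2}{p(y)^2}\right).
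$$
Conditioned on $R$, this is the function $\Phi$ of a restriction of $p$, evaluated at a uniform point. Lemma \ref{phiLem} gives $\pr(W>L)\leq\gamma/2$.

Now condition on $y$ instead. The events $j\in R$ are still independent. Such an event has probability $1$ if $y_j\neq x_j$, and probability $\delta/(1-\delta)$ otherwise. So $W$ is a sum of independent variables in $[0,1]$, with mean $M\geq\delta\Phi_p(y)$ and variance at most $M$. If $\Phi_p(y)>2L/\delta$, then $M>2L\geq8$, and Chebyshev's inequality gives $W>M/2>L$ with conditional probability at least $1/2$. We conclude that
$$
\pr(\Phi_p(y)>2L/\delta)\leq2\,\pr(W>L)\leq\gamma,
$$
as required.
\end{proof}

\subsection{Counting Prominent Coordinates}\label{countSec}

We first treat vectors that lie in a subspace of small dimension. The method, which is to hash the coordinates and use leverage scores within each block, comes from robust regression; see Clarkson, Wang and Woodruff \cite{CWW}.

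\begin{lem}\label{subspaceLem}
Let $V\subseteq\R^n$ be a subspace of dimension $m$ and let $q\geq1$. At most $12qm$ coordinates are $q$-prominent in some vector of $V$.
\end{lem}
\begin{proof}
Let $U$ be the set of these coordinates. Assign each of the $n$ coordinates independently and uniformly to one of $b=\lceil2q\rceil\leq3q$ blocks. Call $i$ a \emph{leader} if some $v\in V$ has $v_i^2>\sum_jv_j^2$, where the sum runs over the other members of the block of $i$.

Suppose that $i$ is $q$-prominent in $v\in V$. The sum of $\min(1,v_j^2/v_i^2)$ over the other members of its block has mean at most $q/b\leq1/2$. With probability at least $1/2$ this sum is less than $1$. In that case no term is truncated, and $i$ is a leader. So some assignment has at least $|U|/2$ leaders.

Fix a block $J$, and let $\Pi$ be the orthogonal projection of $\R^J$ onto $\{v_J:v\in V\}$. If $i\in J$ is a leader with witness $v$, then $\Pi_{ii}\geq v_i^2/|v_J|^2>1/2$. The diagonal entries of $\Pi$ are nonnegative and sum to at most $m$, so $J$ contains at most $2m$ leaders. Hence $|U|/2\leq2mb\leq6qm$.
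\end{proof}

To reach this situation we identify variables, as in Peres's proof of the noise stability of halfspaces \cite{Peres} (see also \cite{DHK}).

\begin{defn}
Choose $a\in\cube^n$ and $h:\{1,\ldots,n\}\rightarrow\{1,\ldots,b\}$ uniformly and independently. For $z\in\cube^b$ let $x(z)_i=a_iz_{h(i)}$. We call $Q=\{x(z):z\in\cube^b\}$ a \emph{random cube with $b$ blocks}.
\end{defn}

\begin{lem}\label{hitLem}
Let $k$ be a positive integer and let $E\subseteq\cube^n$ have measure $\mu\geq e^{-k}$. A random cube with $k^2$ blocks meets $E$ with probability at least $1/15$.
\end{lem}
\begin{proof}
Let $b=k^2$, and let $Z$ be the fraction of $z\in\cube^b$ with $x(z)\in E$. Each $x(z)$ is uniform, so $\E[Z]=\mu$. For fixed $z$ and $z'$, the points $x(z)$ and $x(z')$ are $\theta$-correlated with $\theta=z\cdot z'/b$. For uniform $z$ and $z'$, this $\theta$ is an average of $b$ independent signs, so $\E[e^{t\theta}]\leq e^{t^2/(2b)}$ for all real $t$. By Lemma \ref{SSELem},
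$$
\E[Z^2]\leq\mu^2\,\E\left[e^{2k|\theta|}\right]\leq2\mu^2e^{2k^2/b}=2e^2\mu^2.
$$
Therefore $\pr(Z>0)\geq\E[Z]^2/\E[Z^2]\geq1/15$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{countProp}]
Let $N$ be the number of $i$ with $\mu_i(q)\geq e^{-k}$, and let $Q$ be a random cube with $k^2$ blocks. By Lemma \ref{hitLem}, each such $i$ is $q$-prominent somewhere on $Q$ with probability at least $1/15$. Fix a $Q$ for which this happens for at least $N/15$ coordinates.

The map $z\mapsto\nabla p(x(z))$ is a polynomial of degree at most $d-1$ on $\cube^{k^2}$ with coefficients in $\R^n$. Its values lie in the span of these coefficients, which has dimension at most
$$
\sum_{j=0}^{d-1}\binom{k^2}{j}\leq e\,k^{2d-2}.
$$
Lemma \ref{subspaceLem} now gives $N\leq15\cdot12e\cdot q\,k^{2d-2}\leq500\,q\,k^{2d-2}$.
\end{proof}

\subsection{Putting it Together}\label{togetherSec}

The next lemma applies to every Boolean function. Smoothing a function and then rounding it to obtain a small boundary is a device from \cite{KNOW}. Related isoperimetric proofs of junta theorems appear in \cite{KO,EKLM}.

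\begin{lem}\label{smoothLem}
Let $f$ be Boolean, let $0<\delta\leq1/2$, and let $H$ be a set of coordinates. Put
$$
\beta=\pr\left(|\partial_iT_\delta f(A)|>1/8\textrm{ for some }i\notin H\right).
$$
Then the coordinates outside $H$ can be fixed so that the resulting function is $\delta^{-1/2}(32\ns_\delta(f)+2\beta)$-close to $f$.
\end{lem}
\begin{proof}
Write $\nu=\ns_\delta(f)$, $g=T_\delta f$, and $u=\max(-1,\min(1,2g))$. The function $1-fg$ is nonnegative and has mean $2\nu$. So $fg\geq3/4$ outside a set of measure at most $8\nu$. Wherever $fg\geq3/4$ we have $u=f$, and hence $\|f-u\|_1\leq16\nu$.

Let $\nabla'$ denote the gradient in the coordinates outside $H$. If $f(x)g(x)\geq3/4$ and $|\partial_ig(x)|\leq1/8$, then $f(x)g(x^i)\geq1/2$, and so $u(x^i)=u(x)$. Thus $\nabla'u$ vanishes outside a set of measure at most $8\nu+\beta$. By Lemma \ref{gradLem}, we also have $|\nabla'u|\leq2|\nabla g|\leq\delta^{-1/2}$ everywhere.

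Let $\bar u$ be the average of $u$ over the coordinates outside $H$. Applying Lemma \ref{poincareLem} for each setting of the coordinates in $H$, we obtain
$$
\|f-\bar u\|_1\leq16\nu+\frac\pi2\cdot\frac{8\nu+\beta}{\sqrt\delta}\leq\frac{32\nu+2\beta}{\sqrt\delta}.
$$
Let $A'$ agree with $A$ on $H$ and with $B$ elsewhere. Since $\bar u(A)=\bar u(A')$,
$$
\pr(f(A)\neq f(A'))=\tfrac12\E[|f(A)-f(A')|]\leq\|f-\bar u\|_1.
$$
Some value of $B$ does at least as well as the average.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noiseThm}]
Write $f=\sgn(p)$. For a large absolute constant $C_1$, set
$$
q=\delta^{-1}(16d)^{C_0d},\qquad k=\left\lceil C_1\left(d\log(2d)+\log\frac1{\delta\eta}\right)\right\rceil,\qquad H=\{i:\mu_i(q)\geq e^{-k}\}.
$$
Proposition \ref{countProp} gives $|H|\leq500qk^{2d-2}$, which is within the claimed bound.

Let $E$ be the set of points at which some coordinate outside $H$ is $q$-prominent. Group these coordinates according to the integer $j\geq k$ for which $e^{-j-1}\leq\mu_i(q)<e^{-j}$. If $C_1$ is large enough, then $(j+1)^{2d-2}\leq e^{j/2}$ for all $j\geq k$, and Proposition \ref{countProp} gives
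$$
\pr(A\in E)\leq\sum_{j\geq k}500\,q\,(j+1)^{2d-2}e^{-j}\leq1300\,q\,e^{-k/2}\leq\frac{\eta\sqrt\delta}{32}.
$$

Apply Proposition \ref{pivotProp} with $\gamma=1/16$. For every $x$ and every $i\notin H$,
$$
|\partial_iT_\delta f(x)|\leq\pr_{y\sim N_\delta(x)}(i\textrm{ is pivotal at }y)\leq\frac1{16}+T_\delta1_E(x).
$$
The right side does not depend on $i$. By Markov's inequality, the quantity $\beta$ of Lemma \ref{smoothLem} is at most $16\,\pr(A\in E)\leq\eta\sqrt\delta/2$. That lemma now provides an approximation with the claimed error. It is a restriction of $f$, and so it is a degree-$d$ PTF.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm} and Corollary \ref{DSCor}]
Let $K=\as(f)/\epsilon$. If $f$ is $\epsilon$-close to a constant, no variables are needed. Otherwise $f$ takes its less likely value with probability $\mu\in(\epsilon,1/2]$. Then \eqref{isoEqn} gives $\as(f)\geq2\epsilon$, and by concavity it also gives $\as(f)\geq\min(2\epsilon\log_2(1/\epsilon),1)$. It follows that
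\begin{equation}\label{KEqn}
K\geq\max(2,\log(1/\epsilon)).
\end{equation}

Apply Theorem \ref{noiseThm} with $\delta=(64K)^{-2}$ and $\eta=\epsilon/2$. The error is at most $32\sqrt\delta\,\as(f)+\epsilon/2=\epsilon$, and the number of variables is at most
\begin{equation}\label{sizeEqn}
(2d)^{O(d)}K^2(\log(K/\epsilon))^{2d-2}.
\end{equation}
Since $K/\epsilon\leq((1+\as(f))/\epsilon)^2$, this proves Theorem \ref{mainThm}.

By \eqref{KEqn} we have $\log(K/\epsilon)\leq2K$, so \eqref{sizeEqn} is at most $(2d)^{O(d)}K^{2d}$. If $K\geq d$, this is $K^{O(d)}$. If $2\leq K<d$, then Friedgut's theorem gives a junta of size $2^{O(K)}\leq K^{O(d)}$. This proves Corollary \ref{DSCor}.
\end{proof}

\subsection{A Lower Bound}\label{lowerSec}

The following construction extends the halfspace example of \cite[Proposition 14]{DS}.

\begin{prop}\label{lowerProp}
Fix $d$, let $k$ be sufficiently large, and let $M\geq k^2$ be odd. Put $N=\binom{k}{d-1}$. There are a degree-$d$ PTF $f$ and an $\epsilon=\Theta(N2^{-k})$ such that $\as(f)=O(\epsilon\sqrt M)$, while every function that is $\epsilon$-close to $f$ depends on at least $NM/4$ variables.
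\end{prop}
\begin{proof}
Take $k$ address variables, and write them as $s_j=(1+x_j)/2\in\{0,1\}$. For each set $R\subseteq\{1,\ldots,k\}$ of size $d-1$, take a group of $M$ new variables and let $\ell_R$ be their sum. Let $f=\sgn(p)$, where
$$
p=\sum_R\ell_R\prod_{j\in R}s_j-2NM\left(\sum_js_j-(d-1)\right).
$$
Then $f=1$ when $\sum_js_j<d-1$ and $f=-1$ when $\sum_js_j>d-1$. When $s$ is the indicator of $R$, we have $f=\sgn(\ell_R)$.

The event $\sum_js_j=d-1$ has probability $\mu=N2^{-k}$, and every edge on which $f$ changes has an endpoint in this event. Hence $\as(f)\leq\mu\sqrt M+2k\mu\leq3\mu\sqrt M$.

A function of fewer than $NM/4$ variables sees fewer than $M/2$ variables in at least half of the groups. Fix such a group $R$. By Chebyshev's inequality, the variables that are seen have a sum of absolute value at most $\sqrt M$ with probability at least $1/2$. By the central limit theorem, the sum of the others exceeds $\sqrt M$ in each direction with probability $\Omega(1)$. So when $s$ is the indicator of $R$, the function disagrees with $f$ with conditional probability at least some absolute constant $c>0$. Its total error is at least $c\mu/2$, and we take $\epsilon=c\mu/4$.
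\end{proof}

Letting $M\rightarrow\infty$ shows that the exponent $2$ in Theorem \ref{mainThm} cannot be lowered. Taking $M=\Theta(k^2)$ gives $\as(f)/\epsilon=O(k)$ and $\log((1+\as(f))/\epsilon)=O(k)$, while $\Omega_d(k^{d+1})$ variables are needed. So the power of the logarithm must be at least $d-1$. The same choice shows that a bound in terms of $\as(f)/\epsilon$ alone needs exponent at least $d+1$. The exponent in Conjecture \ref{DSConj} therefore has the right order.

\section{Spectral Entropy}\label{entSec}

We now prove Theorem \ref{entThm}. As in \cite{WWW}, we bound the entropy by exhibiting a code for the spectral sample, which is the random set $\mathcal S$ with $\pr(\mathcal S=S)=\hat f(S)^2$. Note that $\pr(i\in\mathcal S)=\Inf_i(f)$ and $\E[|\mathcal S|]=\as(f)$. We write $\log_+=\max(0,\log)$.

Let $f=\sgn(p)$ be nonconstant. In this section $i$ ranges over the coordinates with $\Inf_i(f)>0$, and $q$ ranges over the powers of two $1,2,4,\ldots$. When $\mu_i(q)>0$, let $k_i(q)$ be the least positive integer $k$ with $\mu_i(q)\geq e^{-k}$. Define
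$$
\lambda_i=\min\left\{q\,k_i(q)^{4d-4}:\mu_i(q)>0\right\}.
$$
The set is nonempty because a pivotal coordinate is always $n$-prominent. We first show that $\mathcal S$ has a short description if its members have $\lambda_i$ not much larger than $|\mathcal S|$.

\begin{lem}\label{codeLem}
We have
$$
\Ent(f)\leq O(\as(f))+2\,\E\left[\sum_{i\in\mathcal S}\log_+\frac{\lambda_i}{|\mathcal S|}\right].
$$
\end{lem}
\begin{proof}
Fix $t\geq q$. Among the $i$ with $q\,k_i(q)^{4d-4}\leq t$, take the largest value of $k_i(q)$ and apply Proposition \ref{countProp} to it. This shows that there are at most $500\sqrt{qt}$ such $i$. Summing over $q\leq t$ gives $\#\{i:\lambda_i\leq t\}=O(t)$. Splitting the $\lambda_i$ into dyadic ranges, we find an absolute constant $C_2\geq1$ such that for all $m\geq1$,
$$
\sum_i\min(1,m^2/\lambda_i^2)\leq C_2m.
$$

For nonempty $S$, let
$$
w(S)=(2eC_2)^{-|S|}\prod_{i\in S}\min(1,|S|^2/\lambda_i^2).
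$$
The sets of size $m$ have total weight at most $(2eC_2)^{-m}(C_2m)^m/m!\leq2^{-m}$, so $\sum_Sw(S)\leq1$. Put $\sigma=\pr(\mathcal S\neq\emptyset)=\var(f(A))$. The empty set contributes $(1-\sigma)\log(1/(1-\sigma))\leq\sigma$ to the entropy. The log-sum inequality, applied to the other sets, gives
$$
\Ent(f)\leq\sigma+\sigma\log(1/\sigma)+\sum_{S\neq\emptyset}\hat f(S)^2\log(1/w(S)).
$$
The first two terms are $O(\as(f))$ by \eqref{isoEqn}. Expanding $\log(1/w(S))$ finishes the proof.
\end{proof}

\begin{lem}\label{spectralLem}
For each $i$,
$$
\E\left[\log_+\frac{\lambda_i}{|\mathcal S|}\ \Big|\ i\in\mathcal S\right]=O\left(d\log(2d)+(d-1)\log\log\frac e{\Inf_i(f)}\right).
$$
\end{lem}
\begin{proof}
Write $a=\Inf_i(f)$, and for integers $j\geq1$ let $P_j=\pr(|\mathcal S|\leq4^{-j}\lambda_i\mid i\in\mathcal S)$. The expectation is at most $(1+\sum_jP_j)\log4$.

Fix $j$ and let $m=4^{-j}\lambda_i$. If $m<1$, then $P_j=0$. Otherwise put $\delta=1/(4m)$, let $q$ be the power of two in $(2^{j-1}m,2^jm]$, and let
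$$
\gamma_j=d\cdot2^{-(j-3)/(C_0d)}.
$$
Then $q\delta\geq2^{j-3}=(d/\gamma_j)^{C_0d}$. Since $(1-2\delta)^{|S|-1}\geq1/2$ when $1\leq|S|\leq m$, we have for $y\sim N_\delta(A)$ that
$$
aP_j\leq2\sum_{S\ni i}(1-2\delta)^{|S|-1}\hat f(S)^2=2\,\E[\partial_if(A)\,\partial_if(y)]\leq2\,\pr(i\textrm{ is pivotal at both }A\textrm{ and }y).
$$
If $\gamma_j\leq1/2$, apply Proposition \ref{pivotProp} at each value of $A$ where $i$ is pivotal. As $y$ is uniform, the last probability is at most $a\gamma_j+\mu_i(q)$. Hence
$$
P_j\leq2\gamma_j+2\mu_i(q)/a,
$$
and this bound is trivial if $\gamma_j>1/2$. The first terms contribute $\sum_j\min(1,2\gamma_j)=O(d\log(2d))$ to $\sum_jP_j$.

For the second terms, note that $q\leq2^{-j}\lambda_i$. By the definition of $\lambda_i$, either $\mu_i(q)=0$ or $k_i(q)^{4d-4}\geq2^j$. When $d=1$ only the first case is possible, and we are done. When $d\geq2$ we obtain
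$$
\mu_i(q)/a\leq\exp\left(\Lambda-2^{j/(4d-4)}\right),\qquad\textrm{where }\Lambda=\log(e/a)\geq1.
$$
We use the bound $P_j\leq1$ for $j\leq(4d-4)\log_2(2\Lambda)$. For larger $j$ the right side is at most $\exp(-2^{j/(4d-4)}/2)$, and these terms sum to $O(d)$.
\end{proof}

Multiplying the bound of Lemma \ref{spectralLem} by $\Inf_i(f)$, summing over $i$, and substituting into Lemma \ref{codeLem} proves Theorem \ref{entThm}.

\section{Concluding Remarks}

For $d\geq2$, the best power of the logarithm in Theorem \ref{mainThm} lies between $d-1$ and $2d-2$. The gap comes from the $k^2$ blocks in Lemma \ref{hitLem}. That lemma cannot be improved, since by the birthday bound a subcube of codimension $k$ requires $\Omega(k^2)$ blocks. Proposition \ref{countProp} may nevertheless hold with $k^{d-1}$ in place of $k^{2d-2}$. Our examples force only a logarithm of $1/\epsilon$, and we do not know whether $O_{d,\epsilon}(\as(f)^2)$ variables always suffice.

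We also leave open whether $\Ent(f)=O_d(\as(f))$ for PTFs of degree $d\geq2$. The code of Section \ref{entSec} uses a single ranking of the coordinates, which is wasteful for the functions of Proposition \ref{lowerProp}. Removing the doubly logarithmic factor seems to require a code that first specifies an address and then ranks the coordinates accordingly.

\end{document}
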